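\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,tabularx}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\newtheorem{defn}[thm]{Definition}
\newcommand{\X}{\mathcal X}
\newcommand{\T}{\mathcal T}

\title{Breadth versus Overlap in Language Generation:\\
An Exponential Gap in the Local Lemma for Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A generator that learns from positive examples should cover every large region of its target language. When regions overlap, they compete for its outputs. Kleinberg and Wei recently analyzed this competition for boxes in a lattice by means of a finite claiming game. For arbitrary regions the game leads to Beck's Neighborhood Conjecture, which asks whether the Lov\'asz Local Lemma holds for Maker--Breaker games.

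\emph{(1) The local lemma bound fails by an exponential factor.}
For all large $n$, Maker wins on an $n$-uniform hypergraph in which every edge meets at most $1.9998^n$ edges. The smallest maximum degree previously known to permit a Maker win was $(1+o(1))2^n/(en)$. This refutes the forms of Beck's conjecture with degree bounds $2^{n-c}/n$ and $2^n/n^c$, for every constant $c$.

\emph{(2) Saved moves restore it.}
If Breaker may save moves and spend them later, the threshold for the maximum degree is $(1+o(1))2^n/(en)$. No bounded reserve of moves has this effect.

\emph{(3) An exact law for breadth.}
Suppose each string lies in at most $\beta^n$ regions of size $n$, where $1\le\beta\le2$. For generators that may save outputs, the optimal worst-case local density on targets of finite Cantor--Bendixson point rank is the root $a\le1/2$ of $2^{1-H(a)}=\beta$. Generators that produce one string per example violate this law. They can be held to density zero at $\beta=1.9998$, even when the target is known.
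\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

A generative model can produce only valid strings and still ignore whole topics or styles. Ruling this out means imposing one coverage requirement for each region of the language. There are many such requirements, each string takes part in many of them, and the model has a limited supply of outputs. This paper studies how much overlap among the requirements a generator can tolerate.

\paragraph{The model.}
We work with generation in the limit, due to Kleinberg and Mullainathan \cite{KM}. There is a countable set $U$ of strings and a countable family $\X=\{L_1,L_2,\ldots\}$ of infinite subsets of $U$. An adversary picks a target $K\in\X$ and lists all of it as $x_1,x_2,\ldots$, with repetitions allowed. In round $t$ the generator sees $x_t$ and may output \emph{fresh} strings, meaning strings not yet input or output. It is \emph{eventually valid} if, for every target and enumeration, its output set $O$ is infinite and $O\setminus K$ is finite. Generators are deterministic and computationally unrestricted.

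We compare three limits on the rate of output.
\begin{itemize}
\item \emph{Ordinary:} at most one output per round. This includes the standard model.
\item \emph{Buffer $B$:} at most $u+B$ outputs in any $u$ consecutive rounds. Here $B\ge0$ is a fixed integer, and $B=0$ is the ordinary rule.
\item \emph{Budget:} at most $t$ outputs in the first $t$ rounds, for every $t$.
\end{itemize}
All three allow one output per example in the long run. They differ only in timing.

\subsection{The tension between breadth and overlap}

Kleinberg and Wei \cite{KWholes,KW} measure local breadth on axis-parallel boxes in $\mathbb Z^d$. We allow each language $L$ to carry an arbitrary family $\T_L$ of finite subsets of $L$, called \emph{tests}.

\begin{defn}[Local density and overlap rate]
With the convention $\inf\emptyset=1$, the \emph{local density} of $O$ in $L$ is
\[
\delta(O,L)=\lim_{n\to\infty}\ \inf_{Q\in\T_L,\ |Q|\ge n}\frac{|O\cap Q|}{|Q|}.
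\]
Let $\Delta_n(L)$ be the supremum, over strings $x$, of the number of tests in $\T_L$ of size $n$ that contain $x$. The \emph{overlap rate} of $L$ is
\[
\beta(L)=\max\Bigl\{1,\ \limsup_{n\to\infty}\Delta_n(L)^{1/n}\Bigr\}.
\]
\end{defn}

If the tests are the traces of boxes, $\delta$ is lower Banach density. If only boxes $R$ with $|L\cap R|\ge\log^{1+\tau}(2+|R|)$ are used, for some $\tau>0$, the overlap rate is $1$. Indeed, a trace of size $n$ then comes from a box of volume $e^{o(n)}$, and only $e^{o(n)}$ such boxes contain a given point.

There is a natural prediction for larger rates. Let $H$ be the binary entropy function, and put
\[
\rho(a)=2^{1-H(a)}\qquad(0\le a\le1/2).
\]
Let $\alpha:[1,2]\to[0,1/2]$ be the inverse of $\rho$, and set $\alpha(\beta)=0$ for $\beta>2$. If fair coins divide the strings between the generator and the adversary, the generator gets at most $an$ points of an $n$-point test with probability $\rho(a)^{-n}e^{o(n)}$. The Lov\'asz Local Lemma \cite{EL} therefore suggests that density $\alpha(\beta)$ is available at overlap rate $\beta$. In particular it suggests positive density whenever $\beta<2$.

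\begin{quest}\label{q:main}
Can a generator that faces an adversarial enumeration achieve the breadth predicted by the local lemma?
\end{quest}

\subsection{Earlier work: claiming games and the Neighborhood Conjecture}

Following \cite{KW}, we study Question~\ref{q:main} through a game on a finite board with a family of tests. In each round Black, the adversary, claims a free point. Then White, the generator, claims free points subject to one of the three rules above. She may always pass. Black \emph{wins} if he claims every point of some test. Under the ordinary rule this is the Maker--Breaker game, with Black as Maker. The \emph{degree} of a family is the largest number of tests through one point.

Erd\H{o}s and Selfridge \cite{ES} proved that White wins on every $n$-uniform family with fewer than $2^{n-1}$ tests. This is the union bound for games. Kleinberg and Wei \cite[Appendix~A]{KW} combine potentials of this kind across a hierarchy of cubes. For boxes above the threshold $\log^{1+\tau}$, they obtain density $1/2-\varepsilon$ at every target of finite Cantor--Bendixson point rank \cite[Theorem~8.2]{KW}. This agrees with the prediction $\alpha(1)=1/2$, but the argument depends on the geometry of the lattice.

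Whether a global count can be replaced by a local one in general is Beck's Neighborhood Conjecture \cite[Open Problem~9.1]{Beck}. Its strongest form says that White wins if each test meets fewer than $2^{n-1}$ others. Beck also lists successively weaker forms, in which the degree is at most
\begin{equation}\label{eq:forms}
2^{n-c}/n\ \text{ for a large constant }c,\qquad
2^n/n^c\ \text{ for a large constant }c,\qquad
c^n\ \text{ for some }c>1.
\end{equation}
Gebauer \cite{Geb} refuted the strongest form by a constant factor. Gebauer, Szab\'o and Tardos \cite{GST} then found wins for Black of degree $(1+o(1))2^n/(en)$, the smallest previously known. These examples leave all of \eqref{eq:forms} intact; see \cite{Gy} for a recent account.

In these examples Black wins by a pairing strategy, and this limits how far they can go. A pairing win yields an unsatisfiable $n$-CNF formula of comparable degree \cite{Geb}. The local lemma then forces the degree to be $\Omega(2^n/n)$.

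\subsection{Main results: the answer depends on timing}

\textbf{The local lemma gives the right answer when moves can be saved, and it is wrong by an exponential factor when they cannot.} Table~\ref{tab:results} gives an overview.

\begin{table}[ht]
\centering\small
\begin{tabularx}{\textwidth}{@{}lXl@{}}
\toprule
Setting & Conclusion & Reference\\
\midrule
Ordinary game, or any buffer & Black can win at degree $1.9998^n$. & Thm.~\ref{thm:gap}\\
\addlinespace
Budget game & The threshold degree is $(1+o(1))2^n/(en)$. & Thm.~\ref{thm:budget}\\
\addlinespace
Language generation & Budget generators approach $\alpha(\beta)$, which is optimal. Ordinary generators cannot. & Thm.~\ref{thm:law}\\
\bottomrule
\end{tabularx}
\caption{Summary of results.}\label{tab:results}
\end{table}

Our main theorem is the counterexample.

\begin{thm}[Exponential gap]\label{thm:gap}
\leavevmode
\begin{enumerate}[(i)]
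\item For all sufficiently large $n$, there is an $n$-uniform family in which each test meets at most $1.9998^n$ tests and on which Black wins the ordinary game.
\item For every $a\in[0,1/2)$ there is $\beta_a\in(1,\rho(a))$ with the following property. For all sufficiently large $n$, there is an $n$-uniform family in which each test meets at most $\beta_a^n$ tests and on which Black can claim at least $(1-a)n$ points of some test in the ordinary game.
\item In both cases, for every $B$, Black achieves the same against buffer $B$ on finitely many disjoint copies of the family.
\end{enumerate}
\end{thm}

A test meets itself, so these bounds also apply to the degree. Part~(i) refutes the first two forms in \eqref{eq:forms} for every $c$, and it rules out the third for $c\ge1.9998$. We do not determine the optimal base, and we do not address the third form for smaller $c$.

The budget rule was recently introduced by L\"uderssen, Nie{\ss}en and Rathke \cite{LNR}, who used it to study the triangle game and other subgraph games. Under this rule the first form in \eqref{eq:forms} is true, and we find the sharp constant.

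\begin{thm}[Local lemma for budget games]\label{thm:budget}
Let $D^*(n)$ be the least degree of an $n$-uniform family on which Black wins the budget game. For $n\ge4$,
\[
\frac{2^n}{en}<D^*(n)\le\bigl(1+O(n^{-1/2})\bigr)\frac{2^n}{en}.
\]
\end{thm}

The counterexample and the budget strategy together answer Question~\ref{q:main}. Point rank is recalled in Section~\ref{sec:guess}.

\begin{thm}[Breadth versus overlap]\label{thm:law}
\leavevmode
\begin{enumerate}[(i)]
\item \emph{Achievability.} For every countable $\X$, all families of tests, and every $\varepsilon>0$, one eventually valid budget generator satisfies
\[
\delta(O,K)\ge\alpha(\beta(K))-\varepsilon
\]
on every enumeration of every $K\in\X$ of finite Cantor--Bendixson point rank.
\item \emph{Optimality.} For every $\beta\in[1,2]$ there is a language $K$ with $\beta(K)\le\beta$ such that every budget generator has $\delta(O,K)\le\alpha(\beta)$ on some enumeration.
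\item \emph{Separation.} For every $a\in[0,1/2)$ there is a language $K$ with $\alpha(\beta(K))>a$ such that every generator with a finite buffer has $\delta(O,K)\le a$ on some enumeration. For $a=0$ we may take $\beta(K)\le1.9998$.
\end{enumerate}
Parts (ii) and (iii) hold for the rank-zero family $\X=\{K\}$.
\end{thm}

\subsection{Proof strategy and relation to earlier methods}

\paragraph{Two easy games whose union is hard.}
The counterexample is built on a grid with exponentially many rows. \emph{Row tests} punish White if Black gets a small linear lead in a single row. She can defend all of them by always replying in the row where Black has just played. \emph{Rectangle tests} use many rows and a common set of columns. There are far fewer than $2^n$ of them in total, so she can defend all of them with the Erd\H{o}s--Selfridge strategy. We show that she cannot do both.

Black plays one column across many rows. A reply in the same row does nothing to stop him from taking that column in the other rows. A reply elsewhere gives him a lead in the neglected row. Keeping the neglected rows and discarding the rest is the idea of the box game of Chv\'atal and Erd\H{o}s \cite{CE}. A competition between rows and columns also drives the impossibility results in \cite[Sections~6 and~9]{KW}. What is new here is that Black chooses each column once for all rows. The number of possible choices is therefore paid once, however many rows a test uses.

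\paragraph{Why saving helps.}
In the budget game we give each test an account. Each Black move pays at most one unit into the accounts, and White claims a point whenever the tests through it can jointly pay one unit. This combines Erd\H{o}s--Selfridge weights with a payment rule like that of Phragm\'en's election method \cite{Jan}. Local budgets also appear in the triangle strategy of \cite{LNR}. One Black move may make many points affordable at once, and this is where saved moves are used.

\paragraph{An unknown target.}
We use the critical languages of \cite{KM}, together with the protected sets and pullbacks of \cite{KWholes,KW}. Arbitrary tests come with no partition of space into boards. Instead, each test starts to remember the generator's guesses at its own time. At a target of rank $r$, the uncertainty costs a large $n$-point test at most $\lceil\sqrt n\rceil+r$ points.

\part{One reply per move}

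\section{A lead or a rectangle}\label{sec:dichotomy}

\subsection{Sweeps}

Let $A$ be a finite collection of disjoint parts of the board, each with a designated free point. Black \emph{sweeps} $A$ as follows. As long as there is a part in which neither player has played since the sweep began, he claims its designated point. Such a part is \emph{served}. The sweep includes White's reply to his last claim.

Let $X$ be the set of served parts in which White claims no point during the sweep. Let $Y\supseteq X$ be the set of served parts in which she claims at most one.

\begin{lem}\label{lem:sweep}
If White has buffer $B$, then $|X|+|Y|\ge|A|-B$.
\end{lem}

\begin{proof}
Suppose $u$ parts are served, so that the sweep lasts $u$ rounds. White claims at least one point in each unserved part, one in each part of $Y\setminus X$, and at least two in each served part outside $Y$. Hence
\[
(|A|-u)+(|Y|-|X|)+2(u-|Y|)\le u+B.
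\]
Rearranging gives the claim.
\end{proof}

A first consequence is that disjoint copies neutralize any buffer.

\begin{cor}\label{cor:copies}
Suppose Black can claim at least $m$ points of some test in the ordinary game on a board $V$. Then he can do so against buffer $B$ on $2^{|V|}(B+1)$ disjoint copies of the game.
\end{cor}

\begin{proof}
Initially all copies are live. In each live copy, Black designates the point prescribed by his strategy there. He sweeps the live copies, keeps those in $Y$, and repeats until he has reached his goal in some copy.

In a copy that is kept, White has replied at most once, and only after Black's move. So each live copy carries a play of the ordinary game. If $N_t$ copies are live after $t$ sweeps, Lemma~\ref{lem:sweep} gives $N_{t+1}\ge(N_t-B)/2$. Thus $N_t+B\ge2^{-t}(N_0+B)$, and $N_t\ge1$ for $t\le|V|$. An ordinary play lasts at most $|V|$ rounds, so Black succeeds.
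\end{proof}

For the rest of this part, White follows the ordinary rule.

\subsection{The grid}

Let $k,q,j,M$ be positive integers with $j\le k/2$ and $M\ge3k$. Put
\begin{equation}\label{eq:N}
g=\frac jk,\qquad
\Pi=\prod_{t=0}^{k-1}\frac{M-2t}{M-t},\qquad
N=\left\lceil\frac{q\,2^{H(g)k}}{\Pi}\right\rceil.
\end{equation}
The board consists of a grid with $N$ rows and $M$ columns, together with a finite set $Z_r$ for each row $r$. We call $Z_r$ the \emph{annex} of the row. The annexes are disjoint from each other and from the grid. Points of the grid are \emph{cells}.

\begin{lem}[Lead or rectangle]\label{lem:dichotomy}
Black can force one of the following outcomes.
\begin{enumerate}
\item[\textup{(R)}] There are $q$ rows and $k$ columns such that he owns all $qk$ cells where they cross.
\item[\textup{(L)}] For some $r$, he owns at least $(M+j)/2$ cells of row $r$ and at least $|Z_r|/2-M$ points of $Z_r$.
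\end{enumerate}
\end{lem}

\begin{proof}
Black plays in phases. After $t$ phases he has a set $C_t$ of $t$ columns, a set $A_t$ of \emph{live} rows, and an integer $i_t\ge0$, his \emph{lead}. He maintains two properties.
\begin{enumerate}[(a)]
\item He has played only in the columns $C_t$, and he owns all cells of these columns in every live row.
\item For each live row $r$, White owns at most $t-i_t$ points in row $r$ and $Z_r$ together.
\end{enumerate}
Initially all rows are live and $i_0=0$. The phases stop as soon as $t=k$ or $i_t=j$.

\emph{One phase.}
By (b), White owns at most $t|A_t|$ cells in live rows. So there is a column $c\notin C_t$ in which she owns the cells of at most $t|A_t|/(M-t)$ live rows. Let $A'$ be the set of live rows whose cell in column $c$ is free. Then
\[
|A'|\ge\frac{M-2t}{M-t}\,|A_t|.
\]
Black sweeps $A'$. Each row together with its annex counts as one part, and its designated point is its cell in column $c$. He sets $C_{t+1}=C_t\cup\{c\}$. Lemma~\ref{lem:sweep} gives $|X|+|Y|\ge|A'|$, so there are two cases.
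\begin{itemize}
\item If $|X|\ge g|A'|$, he sets $A_{t+1}=X$ and $i_{t+1}=i_t+1$.
\item Otherwise $|Y|\ge(1-g)|A'|$, and he sets $A_{t+1}=Y$ and $i_{t+1}=i_t$.
\end{itemize}
Both cases preserve (a) and (b).

\emph{Enough rows stay live.}
Throughout the phases $t\le k$ and $i_t\le j$. Since $g\le1/2$,
\[
|A_t|\ge N\,\Pi\,g^{i_t}(1-g)^{t-i_t}
\ge N\,\Pi\,g^j(1-g)^{k-j}
=N\,\Pi\,2^{-H(g)k}\ge q.
\]
If the phases stop with $t=k$, then (a) gives outcome (R).

\emph{Using a lead.}
Otherwise $i_t=j$. Fix a live row $r$. Black owns $t$ of its cells and White owns at most $t-j$. Black now claims free cells of this row until none remain. White claims at most one point per round, so he finishes at least $j$ cells ahead. He therefore owns at least $(M+j)/2$ cells of the row.

This takes at most $M$ rounds, after which White owns at most $k+M\le2M$ points of $Z_r$. Black then claims free points of $Z_r$ until none remain. He finishes at most $2M$ points behind there, which gives outcome (L).
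\end{proof}

\section{Construction of the counterexample}\label{sec:counter}

We now choose tests so that either outcome of Lemma~\ref{lem:dichotomy} defeats White.

\subsection{Small covering families}

We use the standard random construction of covering designs; see \cite{ESp}.

\begin{lem}\label{lem:cover}
Let $Z$ have $M\ge1$ points, and let $0\le w\le\ell\le h\le M$ be integers. Let $p$ be the probability that a uniformly random $\ell$-subset of $Z$ has at most $w$ points outside a fixed $h$-subset. There is a family of at most $\lceil M/p\rceil$ subsets of size $\ell$ such that every subset of $Z$ of size at least $h$ contains all but at most $w$ points of some member. If $\ell\le M-h$, then
\begin{equation}\label{eq:hyper}
p\ge\binom\ell w\left(\frac{h-\ell}M\right)^{\ell-w}\left(\frac{M-h-\ell}M\right)^w.
\end{equation}
\end{lem}

\begin{proof}
Choose $\lceil M/p\rceil$ members independently and uniformly. The expected number of $h$-subsets for which no member works is at most $2^M(1-p)^{M/p}\le(2/e)^M<1$. For \eqref{eq:hyper}, draw the $\ell$ points one at a time, and sum over the choices of the $w$ draws that fall outside the $h$-subset.
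\end{proof}

\begin{cor}\label{cor:half}
Fix $a\in[0,1/2]$. Let $n$ be large, $|Z|=2n^2$, and $0\le m\le n$. There is a family of at most $\rho(a)^me^{o(n)}$ subsets of size $m$ such that every subset of $Z$ of size at least $n^2-n^{3/2}$ contains at least $(1-a)m$ points of some member. The error term is uniform in $m$.
\end{cor}

\begin{proof}
Apply Lemma~\ref{lem:cover} with $h=\lceil n^2-n^{3/2}\rceil$, $\ell=m$ and $w=\lfloor am\rfloor$. Both ratios in \eqref{eq:hyper} are at least $1/2-n^{-1/2}$, and $\binom mw\ge2^{H(a)m-o(n)}$. Thus $p\ge\rho(a)^{-m}e^{-o(n)}$.
\end{proof}

\subsection{The tests}

Fix $a\in[0,1/2)$, integers $s\ge3$ and $q\ge1$, and a number $g\le1/2$ whose reciprocal is a positive integer. For large $n$, let $k$ be the least multiple of $1/g$ with $qk\ge n$. Thus $k=n/q+O(1)$. Use the board of Section~\ref{sec:dichotomy} with
\[
j=gk,\qquad M=sk,\qquad |Z_r|=2n^2.
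\]
Put $h=\lceil(M+j)/2\rceil$, and let $\ell\le\min\{n,h\}$ be an integer to be chosen below. There are two kinds of tests, all of size $n$.

\paragraph{Rectangle tests.}
For every choice of $q$ rows and $k$ columns, take one $n$-subset of the $qk$ cells where they cross. The number of rectangle tests on the whole board is at most
\begin{equation}\label{eq:rect}
T_{\mathrm{rect}}=N^q\binom Mk.
\end{equation}

\paragraph{Row tests.}
For each row $r$, apply Lemma~\ref{lem:cover} to its $M$ cells, with parameters $h$, $\ell$ and $w=\lfloor a\ell\rfloor$. Apply Corollary~\ref{cor:half} to $Z_r$ with $m=n-\ell$. Take every union of a member of the first family and a member of the second. With $p$ as in Lemma~\ref{lem:cover}, the number of tests belonging to one row is at most
\begin{equation}\label{eq:row}
T_{\mathrm{row}}=p^{-1}\rho(a)^{n-\ell}e^{o(n)}.
\end{equation}

In outcome (R), Black owns a rectangle test. In outcome (L), he owns at least $h$ cells of row $r$ and at least $n^2-M\ge n^2-n^{3/2}$ points of $Z_r$. He then owns at least $(1-a)n$ points of a row test. So in either case he claims at least $(1-a)n$ points of some test.

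Every test involves at most $q$ rows, counting an annex with its row. Each test therefore meets at most
\begin{equation}\label{eq:nbhd}
q\,T_{\mathrm{row}}+T_{\mathrm{rect}}
\end{equation}
tests. It remains to make both terms exponentially smaller than $\rho(a)^n$.

\subsection{Choosing the parameters}

\begin{proof}[Proof of Theorem~\ref{thm:gap}(i)]
Take
\[
a=0,\qquad s=4,\qquad g=\tfrac18,\qquad q=16,\qquad \ell=j.
\]

\emph{Rectangle tests.} We have
\[
\Pi=\prod_{t=0}^{k-1}\frac{4k-2t}{4k-t}=2^k\binom{2k}k\Big/\binom{4k}k.
\]
Use $\binom{2k}k\ge4^k/(2k+1)$ and $\binom{4k}k\le2^{4H(1/4)k}$, together with
\[
4H(1/4)=8-3\log_23<3.246,\qquad H(1/8)=3-\tfrac78\log_27<0.544.
\]
For large $n$, \eqref{eq:N} gives $N\le2^{(0.544+0.246)k}=2^{0.79k}$. Hence
\[
T_{\mathrm{rect}}\le2^{(16\cdot0.79+3.246)k}=2^{15.886k}\le2^{0.993n}<1.991^n.
\]

\emph{Row tests.} Here $w=0$ and $h\ge(M+j)/2$, so
\[
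\frac1p=\prod_{i=0}^{j-1}\frac{M-i}{h-i}
\le2^j\prod_{i=0}^{j-1}\left(1-\frac{j-i}{M+j-2i}\right)
\le2^j\exp\left(-\frac{j^2}{2(M+j)}\right).
\]
Since $j=k/8$ and $M=4k$, we have $j^2/(2(M+j))=k/528\ge n/8448$. Now $2e^{-1/8448}<1.99977$, so \eqref{eq:row} gives $T_{\mathrm{row}}\le1.99977^n$ for large $n$.

By \eqref{eq:nbhd}, each test meets at most $16\cdot1.99977^n+1.991^n$ tests. This is less than $1.9998^n$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}(ii) and (iii)]
Let $\sigma=1-H(a)\in(0,1]$. Choose $s$ large and $g$ small, so that
\[
H(g)+\log_2\frac{s-1}{s-2}<\frac\sigma4
\qquad\text{and}\qquad
x:=\frac gs\le1-2a.
\]
Then choose $q\ge4s/\sigma$.

\emph{Rectangle tests.} Each factor of $\Pi$ is at least $(s-2)/(s-1)$, so $N\le2^{\sigma k/4}$ for large $n$. Also $\binom Mk\le2^{sk}\le2^{\sigma qk/4}$. Thus $T_{\mathrm{rect}}\le2^{\sigma qk/2}=O(\rho(a)^{n/2})$.

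\emph{Row tests.} The function $y\mapsto(1+y)^{1-a}(1-y)^a$ equals $1$ at $y=0$ and is strictly increasing on $[0,1-2a]$. Since $0<x\le1/6$, we can choose $\zeta>0$ so small that $2\zeta<1-x$ and
\[
\kappa:=(1+x-2\zeta)^{1-a}(1-x-2\zeta)^a>1.
\]
Take $\ell=\lfloor\zeta M\rfloor$. For large $n$ we have $M\le qk/4\le n$, and therefore $\ell\le\min\{n,h,M-h\}$. The two ratios in \eqref{eq:hyper} tend to $(1+x-2\zeta)/2$ and $(1-x-2\zeta)/2$. It follows that
\[
p\ge\bigl(\kappa/\rho(a)\bigr)^\ell e^{-o(n)},
\qquad
T_{\mathrm{row}}\le\rho(a)^n\kappa^{-\ell}e^{o(n)}.
\]
Since $\ell/n\to\zeta s/q>0$, any $\beta_a$ with
\[
\max\bigl\{\rho(a)^{1/2},\ \rho(a)\kappa^{-\zeta s/q}\bigr\}<\beta_a<\rho(a)
\]
satisfies (ii). Part (iii) is Corollary~\ref{cor:copies}.
\end{proof}

\part{Saved replies}

\section{The local lemma for budget games}\label{sec:budget}

\subsection{The ledger}

Fix $0<\theta'\le\theta<1$. A \emph{ledger} is a countable list of \emph{accounts}. Each account has a finite set $Q$ of points, parameters $\mu_Q\in(0,1]$ and $\eta_Q>0$, and a balance $m_Q$ that starts at zero. Different accounts may have the same set. We assume that
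\begin{equation}\label{eq:inflow}
\sum_{Q\ni x}\eta_Q\le\theta'\qquad\text{for every point }x.
\end{equation}
Put $\lambda_Q=(1-\theta)\mu_Q$. The \emph{load} of a point is $\Lambda(x)=\sum_{Q\ni x}\mu_Qm_Q$. There are two operations.
\begin{itemize}
\item A \emph{deposit} at $x$ is allowed when $\Lambda(x)<1$. It replaces $m_Q$ by $(1+\lambda_Q)m_Q+\eta_Q$ for every $Q\ni x$.
\item A \emph{withdrawal} at $x$ is allowed when $\Lambda(x)\ge1$. It replaces $m_Q$ by $(1-\mu_Q)m_Q$ for every $Q\ni x$.
\end{itemize}

\begin{lem}\label{lem:ledger}
A sequence of allowed operations with $t$ deposits has at most $(1-\theta+\theta')t$ withdrawals. At all times, $m_Q\le1+1/\mu_Q$ for every account.
\end{lem}

\begin{proof}
A deposit at $x$ raises the sum of all balances by at most $(1-\theta)\Lambda(x)+\theta'\le1-\theta+\theta'$. A withdrawal at $x$ lowers it by $\Lambda(x)\ge1$. The sum starts at zero and stays nonnegative, which proves the first claim.

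A balance $m_Q$ grows only through a deposit at some $x\in Q$. Just before it, $\mu_Qm_Q\le\Lambda(x)<1$, and the deposit adds at most $1$.
\end{proof}

\subsection{The sharp threshold}

\begin{proof}[Proof of Theorem~\ref{thm:budget}]
\emph{White's strategy.}
Suppose the degree $D$ satisfies $1\le D\le2^n/(en)$. Give each test an account, with
\[
\theta=\theta'=2/n,\qquad \mu_Q=1,\qquad \eta_Q=\theta/D.
\]
When Black claims $x$, White makes a deposit at $x$. Then, as long as some free point has load at least $1$, she claims such a point and makes a withdrawal there. Every free point has load less than $1$ when Black moves, so each deposit is allowed. By Lemma~\ref{lem:ledger}, White respects the budget.

Suppose Black has just claimed his $(n-1)$st point of a test $Q$ whose last point is free. The account has had $n-1$ deposits and no withdrawal. Hence
\[
m_Q=\frac\theta D\cdot\frac{(2-\theta)^{n-1}-1}{1-\theta}
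=\frac{2^n(1-1/n)^{n-1}-2}{(n-2)D}
\ge\frac{2^n/e-2}{(n-2)D}\ge\frac{2^n}{enD}\ge1.
\]
Here we used $(1-1/n)^{n-1}\ge1/e$, and $2^n/e\ge n$ for $n\ge4$. The balance cannot fall while the last point is free, so White claims that point in the current round. Thus Black never completes a test.

\emph{Black's strategy.}
We use the following result \cite[Theorem~1.3]{GST}. For each $k\ge1$ there is a finite rooted tree such that
\begin{itemize}
\item every node that is not a leaf has two children;
\item every leaf has depth at least $k$;
\item every node has at most $(2/e+O(k^{-1/2}))2^k/k$ leaves in its subtree within distance $k$ of it.
\end{itemize}
Take $k=n-1$. As in \cite{Geb}, the board is the set of nodes, and the tests are the downward paths of $n$ nodes that end at a leaf. The degree is at most $(1+O(n^{-1/2}))2^n/(en)$.

Call a node \emph{open} if its whole subtree is free and Black owns all its proper ancestors. Initially the root is open. Black always claims an open node. If it is a leaf, he wins. Otherwise its two children become open, and the number of open nodes rises by one.

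Open nodes have disjoint subtrees, so each White claim removes at most one of them. After $t$ rounds without a win, at least $1+t-t=1$ node is open. Black can therefore continue until he claims a leaf.
\end{proof}

\section{The breadth--overlap law}\label{sec:law}

\subsection{Guesses with few surprises}\label{sec:guess}

The finite-evidence topology on $\X$ has the basic open sets $\{L'\in\X:F\subseteq L'\subseteq L\}$, where $L\in\X$ and $F\subseteq L$ is finite \cite{KW}. Delete the isolated points of $\X$, then the isolated points of what remains, and so on. A language deleted in step $r+1$ has \emph{Cantor--Bendixson point rank} $r$.

We need one consequence of this definition \cite[Lemma~3.2]{KW}. If $L$ has finite rank, there is a finite set $P_L\subseteq L$ such that
\begin{equation}\label{eq:rank}
\text{every $L'\in\X$ with $P_L\subseteq L'\subsetneq L$ has smaller rank than $L$.}
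\end{equation}
For all other languages, put $P_L=\emptyset$. Write $S_t=\{x_1,\ldots,x_t\}$.

\begin{lem}\label{lem:guess}
There is a rule that chooses an infinite set $G_t$ from $x_1,\ldots,x_t$ and has the following properties. For every enumeration of every $K\in\X$, there is a time $t_0$ such that:
\begin{enumerate}[(i)]
\item $G_t\subseteq K$ for all $t\ge t_0$;
\item if $K$ has finite rank $r$ and $w\ge t_0$, then $x_t\notin G_w\cup\cdots\cup G_{t-1}$ for at most $r$ rounds $t>w$.
\end{enumerate}
\end{lem}

\begin{proof}
Say that $L_i$ is \emph{listed} at time $t$ if
\begin{itemize}
\item $i\le t$ and $P_{L_i}\subseteq S_t\subseteq L_i$, and
\item $L_i\subseteq L_{i'}$ for every $i'<i$ with $S_t\subseteq L_{i'}$.
\end{itemize}
The listed languages form a finite chain under inclusion. A listed language stays listed until an input falls outside it. Let $G_t$ be the smallest language listed at time $t-1$ that contains $x_t$. If there is none, let $G_t=U$.

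Eventually all of $P_K$ appears, and each earlier language that does not contain $K$ misses an input. So there is $t_0$ such that $K$ is listed at all times from $t_0-1$ onward. This gives (i).

Suppose $K$ has rank $r$. By \eqref{eq:rank}, ranks strictly decrease along the listed chain below $K$. In particular, $G_t$ has rank at most $r$ for $t\ge t_0$. Put $u_0=w$, and let $u_{b+1}$ be the first round after $u_b$ whose input lies outside $G_{u_b}$, if there is one.

Both $G_{u_b}$ and $G_{u_{b+1}}$ are listed at time $u_{b+1}-1$, and only the second contains the next input. Thus $G_{u_b}\subsetneq G_{u_{b+1}}$, and the rank strictly increases. So the sequence has at most $r$ terms after $u_0$. In every other round $t>w$, the input lies in $G_{u_b}$ for the last $u_b<t$. This gives (ii).
\end{proof}

\subsection{The generator}

We now prove Theorem~\ref{thm:law}(i). We may assume $\varepsilon<1/2$. Choose $\theta\in(0,1)$ with
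\[
(1-\theta)\,\rho(1/2-\varepsilon)>1,
\]
and put $\theta'=\theta/2$.

\paragraph{Parameters.}
Let $a_i=\alpha(\beta(L_i))-\varepsilon$. Languages with $a_i\le0$ need no density guarantee and receive no accounts. For the others, put
\[
\mu_i=1-2a_i\in(0,1),\qquad
\lambda_i=(1-\theta)\mu_i,\qquad
F_i(a)=(1+\lambda_i)^{1-a}(1-\mu_i)^a.
\]
The function $F_i$ is strictly decreasing.

We have $1+\lambda_i\ge(1-\theta)(1+\mu_i)$ and $(1+\mu_i)^{1-a_i}(1-\mu_i)^{a_i}=\rho(a_i)$. Since $H$ is concave and $a_i+\varepsilon\le1/2$, we also have $H(a_i+\varepsilon)-H(a_i)\ge1-H(1/2-\varepsilon)$. Therefore
\[
F_i(a_i)\ge(1-\theta)\rho(a_i)
\ge(1-\theta)\,\rho(1/2-\varepsilon)\,\rho(a_i+\varepsilon)>\beta(L_i).
\]
Choose $\gamma_i$ with $\beta(L_i)<\gamma_i<F_i(a_i)$. Then choose $n_i\ge i$ so large that
\[
\sum_{n\ge n_i}\Delta_n(L_i)\,\gamma_i^{-n}\le2^{-i}\theta'.
\]
For each $Q\in\T_{L_i}$ with $|Q|\ge n_i$, open an account with $\mu_Q=\mu_i$ and $\eta_Q=\gamma_i^{-|Q|}$. The accounts of all languages form a single ledger, which satisfies \eqref{eq:inflow}.

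\paragraph{Waking.}
An account $Q$ is \emph{awake} in round $t$ if $|Q|\le t^2$ and $Q\cap S_t\ne\emptyset$. Once awake, it stays awake. Only finitely many accounts are awake in any round. Indeed, each has $i\le n_i\le|Q|\le t^2$ and contains one of $t$ inputs, and $\Delta_n(L_i)$ is finite for $n\ge n_i$.

\paragraph{One round.}
On receiving $x_t$, the generator takes four steps.
\begin{enumerate}
\item If $x_t$ was fresh before this round and $\Lambda(x_t)<1$, make a deposit at $x_t$.
\item Mark as \emph{cleared} every point of $G_t$ that belongs to an awake account. The mark is permanent.
\item As long as some fresh, cleared point has load at least $1$, output such a point and make a withdrawal there.
\item If $t$ is a multiple of $\lceil2/\theta\rceil$, output a fresh point of $G_t$, leaving the ledger unchanged.
\end{enumerate}
By Lemma~\ref{lem:ledger}, Step~3 produces at most $(1-\theta/2)t$ outputs in the first $t$ rounds. Step~4 produces at most $\theta t/2$. So the budget is respected.

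\subsection{Validity and density}

Fix an enumeration of $K=L_i$, and take $t_0$ from Lemma~\ref{lem:guess}.

\paragraph{Validity.}
Only finitely many points are cleared before round $t_0$. From that round onward, every newly cleared point and every output of Step~4 lies in $K$. Hence $O\setminus K$ is finite. Step~4 makes $O$ infinite.

\paragraph{Density.}
Suppose $K$ has finite rank $r$ and $a_i>0$. Let $Q\in\T_K$ have size $n>\max\{n_i,t_0^2\}$. Its account first becomes awake in some round $w>t_0$. Call a point of $Q$ \emph{missed} if it is fresh when it arrives as an input, but no deposit is made there.

We claim that at most $\lceil\sqrt n\rceil+r$ points are missed. Either $w=\lceil\sqrt n\rceil$, or $x_w$ is the first input in $Q$. So at most $\lceil\sqrt n\rceil$ points of $Q$ are input by round $w$.

Now let $t>w$, and suppose that $x_t\in Q$ is fresh on arrival and lies in $G_u$ for some $w\le u<t$. Then it was cleared by round $u$. Step~3 of round $t-1$ did not output it, so its load is less than $1$ and a deposit is made. By Lemma~\ref{lem:guess}(ii), at most $r$ rounds $t>w$ have no such $u$. This proves the claim.

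Write $|O\cap Q|=an$. Every point of $Q\setminus O$ is fresh when it is first input. So the number $d$ of deposits into the account satisfies
\[
d\ge(1-a)n-\lceil\sqrt n\rceil-r,
\]
and there are at most $an$ withdrawals from it. The first deposit makes the balance $\gamma_i^{-n}$, and each later one multiplies it by at least $1+\lambda_i$. Lemma~\ref{lem:ledger} gives
\[
\gamma_i^{-n}(1+\lambda_i)^{d-1}(1-\mu_i)^{an}\le1+1/\mu_i.
\]
This also holds when $d=0$, since the left side is then at most $1$. Consequently
\[
F_i(a)^n\le\gamma_i^n\,(1+1/\mu_i)\,(1+\lambda_i)^{\lceil\sqrt n\rceil+r+1}.
\]
Take $n$th roots and recall that $\gamma_i<F_i(a_i)$. Once $n$ exceeds a bound independent of $Q$, we obtain $F_i(a)<F_i(a_i)$, and hence $a>a_i$. Thus $\delta(O,K)\ge a_i$, which proves Theorem~\ref{thm:law}(i).

\subsection{The adversarial bounds}

In both constructions, $K$ is a disjoint union of finite boards, and $\T_K$ consists of their tests. Fix an ordering of $K$. The adversary works in finite stages and opens each stage with the first string not yet input. This ensures that all of $K$ is enumerated. It then plays as Black on boards that no input or output has touched. Outputs elsewhere are ignored. By freshness, a point claimed by Black never enters $O$.

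\begin{proof}[Proof of Theorem~\ref{thm:law}(ii)]
Let $a=\alpha(\beta)$. For each large $n$, take a board of $2n^2$ points, with the tests given by Corollary~\ref{cor:half} for $m=n$. Then $\Delta_n(K)\le\beta^ne^{o(n)}$, so $\beta(K)\le\beta$.

Suppose the opening input of a stage occurs in round $t$. The adversary picks an untouched board with $n\ge t$ and inputs its fresh points until none remain. If this takes $u$ rounds, the generator has made at most $t+u$ outputs in total. So $2u+t\ge2n^2$, and $u\ge n^2-n$.

By Corollary~\ref{cor:half}, some test $Q$ of size $n$ has $|O\cap Q|\le an$. The sizes tend to infinity over the stages, so $\delta(O,K)\le a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:law}(iii)]
For each large $n$, take infinitely many copies of the board from Theorem~\ref{thm:gap}(ii). Then $\beta(K)\le\beta_a<\rho(a)$, so $\alpha(\beta(K))>a$. When $a=0$, use Theorem~\ref{thm:gap}(i), which gives $\beta(K)\le1.9998$.

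Let the generator have buffer $B$. In successive stages the adversary uses increasing values of $n$. It picks as many untouched copies of the $n$th board as Corollary~\ref{cor:copies} requires, and follows Black's strategy on them. This produces a test $Q$ of size $n$ with $|O\cap Q|\le an$. Hence $\delta(O,K)\le a$.
\end{proof}

\end{document}
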